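\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\rF}{\mathrm F}
\newcommand{\rH}{\mathrm H}
\newcommand{\rd}{\mathrm d}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bt}{\mathbf t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\Ac}{A_{\cris}}
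\newcommand{\Rbar}{\overline R}
\newcommand{\Xbar}{\overline X}
\newcommand{\Mbar}{\overline M}
\newcommand{\Cbar}{\overline C}
\newcommand{\Dbar}{\overline D}
\newcommand{\Kbar}{\overline K}
\newcommand{\wt}{\widetilde}
\newcommand{\ctens}{\mathbin{\widehat\otimes}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Relative Fontaine--Messing theory in degrees up to $2p-3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be smooth and proper over $R=W(k)[\![t_1,\dots,t_d]\!]$, with $k$ perfect of characteristic $p>2$. Liu, Moon and Patel recover the torsion \'etale cohomology of its generic fiber from crystalline cohomology in degrees at most $p-2$. We extend the comparison to degree $2p-3$ by keeping track of one more structure, a Sen operator on crystalline cohomology modulo $p$. The resulting formula for the \'etale lattice fails in degree $2p-2$. We also prove that torsion crystalline cohomology in degree $p-1$ is a relative Fontaine--Laffaille module, and we determine how its Galois representation differs from \'etale cohomology.
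\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a perfect field of characteristic $p>2$, $W=W(k)$, and $X$ is a smooth proper scheme over $R=W[\![t_1,\dots,t_d]\!]$, where $d\ge0$. Liu, Moon and Patel \cite{LMP} compare the torsion crystalline and \'etale cohomology of $X$ in degrees at most $p-2$. The purpose of this paper is to carry the comparison to degree $2p-3$.

\subsection{Relative Fontaine--Messing theory}

Give $R$ the Frobenius $\varphi(t_j)=(1+t_j)^p-1$. Let $\Rbar$ be the integral closure of $R$ in a universal pro-finite \'etale cover of $R[\frac1p]$, and let $G_R$ be its Galois group. Let $\Ac$ be the crystalline period ring of $\Rbar$, made into an $R$-algebra as in \S\ref{ss-period}. Fix $n\ge1$ and put
\[
M^i=\rH^i_\cris(X_n/R_n),\qquad \rF^jM^i=\rH^i_\cris(X_n/R_n,J^{[j]}).
\]
These modules carry divided Frobenii $\varphi_j$ for $j\le p-1$ and a connection $\nabla$. Let $\MF^{[0,r]}_\nabla(R)$ be the category of torsion Fontaine--Laffaille modules over $R$ with weights in $[0,r]$, as in \cite[\S2.2]{LMP}. For $M$ in this category and $r\le p-1$, set
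\[
T_\cris(M)=\bigl(\rF^r(\Ac\otimes_RM)\bigr)^{\varphi_r=1}(-r).
\]

\begin{theorem}[Liu--Moon--Patel]\label{thm-LMP}
For $i\le p-2$, the module $M^i$ belongs to $\MF^{[0,i]}_\nabla(R)$, and $T_\cris(M^i)\simeq\rH^i_\et(X_{\Rbar[1/p]},\Z/p^n)$ as $G_R$-modules. Here any $r$ with $i\le r\le p-2$ may be used.
\end{theorem}

\subsection{The main results}

Crystalline cohomology is computed by divided power envelopes $D$ inside rings with a lift of Frobenius. Each $D/p$ has a derivation $\Theta$, linear over the ambient ring, which is characterized by
\begin{equation}\label{eq-Theta}
\Theta(\gamma_p(y))=\gamma_{p-1}(y)\,\Theta(y)+\varphi_1(y)\qquad(y\in\rF^1D).
\end{equation}
We call it the \emph{Sen operator}. In particular $\Ac/p$ has one. We add this operator to the usual data.

\begin{defn}\label{def-Sen}
A \emph{Sen module over $R$} is a tuple $(M,\rF^jM,\varphi,\nabla,\Theta)$ where
\begin{enumerate}
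\item $M=\rF^0M\supset\rF^1M\supset\cdots$ are $R$-modules such that $M$ and all $M/\rF^jM$ are flat and $p$-adically complete;
\item $\varphi\colon M\to M$ is $\varphi$-semilinear;
\item $\nabla$ is an integrable connection which satisfies Griffiths transversality and for which $\varphi$ is horizontal;
\item $\Theta$ is an $R$-linear endomorphism of $M/p$ with $\Theta(\rF^jM/p)\subset\rF^{j-p}M/p$.
\end{enumerate}
\end{defn}

The module $\Mbar=\Ac\ctens_RM$ has a filtration, a Frobenius and an action of $G_R$, and $\Mbar/p$ has the operator $\Theta=\Theta\otimes1+1\otimes\Theta$. Put
\[
\cK_r(M)=\ker\bigl(\Theta+r\colon\Mbar\to\Mbar/p\bigr),\qquad \rF^j\cK_r(M)=\cK_r(M)\cap\rF^j\Mbar .
\]
We call $M$ \emph{$r$-admissible} if $\Theta$ commutes with $G_R$, if $\Theta+r$ maps $\rF^j\Mbar$ onto $\rF^{j-p}\Mbar/p$ for all $j$, and if $\varphi(\rF^r\cK_r(M))\subset p^r\cK_r(M)$. For a bounded below complex $C$ of $r$-admissible Sen modules we define
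\begin{gather*}
\Syn_r(C)=\bigl[\rF^r\cK_r(C)\xrightarrow{\ p^{-r}\varphi-1\ }\cK_r(C)\bigr],\\
T^i_{r,n}(C)=\rH^i\bigl(\Syn_r(C)/p^n\bigr)(-r).
\end{gather*}
The $G_R$-module $T^i_{r,n}(C)$ is invariant under filtered quasi-isomorphisms (Lemma \ref{lem-invariance}). Our main result is the following.

\begin{theorem}\label{thm-main}
Let $0\le r\le 2p-3$.
\begin{enumerate}
\item The crystalline cohomology of $X/R$ is represented by a complex $C(X)$ of $r$-admissible Sen modules. It does not depend on $r$, and it is functorial in $X$ up to filtered quasi-isomorphism.
\item For $i\le r$ and $n\ge1$, there is a natural $G_R$-isomorphism
\[
T^i_{r,n}(C(X))\simeq\rH^i_\et(X_{\Rbar[1/p]},\Z/p^n).
\]
\item If $i\le r\le p-2$, then $T^i_{r,n}(C(X))=T_\cris(M^i)$.
\end{enumerate}
\end{theorem}

The functor $T_\cris$ is still defined in degree $p-1$, and its relation with \'etale cohomology in that degree is left open in \cite{LMP}. Our second theorem determines it. Write
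\[
\rH^j_s=\rH^j_\et(X_{\bar k},\Z/p^n),\qquad \rH^j_\eta=\rH^j_\et(X_{\Rbar[1/p]},\Z/p^n),
\]
where $X_{\bar k}$ is the geometric closed fiber, and let $\spe^j\colon\rH^j_s\to\rH^j_\eta$ be the specialization map.

\begin{theorem}\label{thm-boundary}
With notation as above,
\begin{enumerate}
\item $M^i$ belongs to $\MF^{[0,i]}_\nabla(R)$ for all $i\le p-1$;
\item there is a natural exact sequence of $G_R$-modules
\[
0\to\rH^{p-1}_s\xrightarrow{(\spe,\,-p)}\rH^{p-1}_\eta\oplus\rH^{p-1}_s\to T_\cris(M^{p-1})\to\ker(\spe^p)\to0 .
\]
\end{enumerate}
\end{theorem}

Thus $\rH^{p-1}_\eta\to T_\cris(M^{p-1})$ is bijective exactly when $\rH^{p-1}_s=0$ and $\spe^p$ is injective.

\subsection{Historical remarks and strategy}

For $d=0$, Theorem \ref{thm-LMP} and Theorem \ref{thm-boundary} (1) go back to Fontaine--Messing \cite{FM} and Kato \cite{Kato}. Faltings \cite{Faltings} treats smooth bases, with coefficients. Prismatic cohomology \cite{BMS1,BS} recovers \'etale cohomology in every degree, but it is a finer invariant than crystalline cohomology. The exact crystalline comparisons drawn from it in \cite{LL25}, \cite[Thm.~6.22]{AMMN} and \cite{TVX} stop at degree or weight $p-2$.

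The closest earlier result beyond that range is due to Li and Liu \cite{LL23}. For $d=0$ they construct a map from $\rH^{p-1}_\eta$ to the Fontaine--Laffaille representation, and they bound its kernel and cokernel by unramified representations related to specialization. Theorem \ref{thm-boundary} (2) is an exact and relative form of their result.

The Sen operator on de Rham cohomology modulo $p$ was discovered by Drinfeld and Bhatt--Lurie \cite[\S4.7]{BL}. Ogus \cite{Ogus} describes it on envelopes, and Petrov \cite{Petrov} computes it on semiperfect rings. It and related structures are used to study $F$-gauges and crystalline lattices in \cite{TVX,GL,BGK}. Our $\Theta$ is modelled on this operator. We construct it directly and do not need to identify the two.

The proof of Theorem \ref{thm-main} rests on one observation. The kernel of $\Theta$ on $\Ac$ is $A_{\inf}+p\Ac$. Modulo $p$, the image of $A_{\inf}$ in $\Ac$ is $A_{\inf}/(p,\xi^p)$, whereas its image in the smaller ring $A_{\inf}+p\Ac$ is $A_{\inf}/(p,\xi^{2p})$. The $r$-th divided Frobenius contracts the ideal $(\xi^{a})$ when $(p-1)a>pr$. For $a=p$ this is the classical bound $r\le p-2$, and for $a=2p$ it is $r\le2p-3$. We use this to identify $\Syn_r(C(X))$ with the syntomic complex of \cite{BMS2,BS}, which we then compare with \'etale cohomology.

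\subsection{Applications}

Let $R=W$ and $K=W[\frac1p]$. Suppose that $M=\rH^i_\cris(X/W)$ and $\rH^{i+1}_\cris(X/W)$ are torsion free. Then $\Theta$ acts on $M/p=\rH^i_\dR(X_k/k)$. Let $T_r(M)$ be the twist by $(-r)$ of the group of $x\in\Ac\otimes_WM$ such that
\[
x\in\rF^r(B_\cris\otimes_WM),\qquad\varphi(x)=p^rx,\qquad(\Theta+r)x\equiv0 \bmod p .
\]

\begin{theorem}\label{thm-lattice}
Under these assumptions,
\begin{enumerate}
\item $T_r(M)\simeq\rH^i_\et(X_{\Kbar},\Z_p)$ as $G_K$-modules if $i\le r\le2p-3$;
\item if $k=\bar k$ and $i\ge2p-2$, there is an abelian scheme $X$ for which the $G_K$-modules $T_i(M)$ and $\rH^i_\et(X_{\Kbar},\Z_p)$ are not isomorphic.
\end{enumerate}
\end{theorem}

Now drop the assumption on torsion. Let $\beta$ be the Bockstein operator on $\rH^*_\dR(X_k/k)$ coming from crystalline cohomology, and put $Q=\beta\Theta-\Theta\beta$. This operator has degree one.

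\begin{theorem}\label{thm-Betti}
Let $X$ be smooth and proper over $W$. Then $Q^2=0$, and
\[
\dim_{\Fp}\rH^i_\et(X_{\Kbar},\Fp)\le\dim_k\rH^i\bigl(\rH^*_\dR(X_k/k),Q\bigr)
\]
for all $i$, with equality for $i\le2p-3$.
\end{theorem}

Over $W$ this sharpens the inequality $\dim\rH^i_\et\le\dim\rH^i_\dR$ of \cite{BMS1}.

\begin{rem}
Theorem \ref{thm-lattice} (2) shows that $2p-3$ is the exact range of our formula for the \'etale lattice. We do not prove that every other recipe using the same data fails in degree $2p-2$. We also do not decide whether the inequality of Theorem \ref{thm-Betti} can be strict in that degree.
\end{rem}

\subsection{Outline}

In \S\ref{s-Sen} we construct $\Theta$ and $C(X)$. In \S\ref{s-FL} we prove Theorem \ref{thm-boundary} (1). The comparison map is built in \S\ref{s-comp}, where the proofs of Theorems \ref{thm-main} and \ref{thm-boundary} are completed. The applications are proved in \S\ref{s-app}.

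\subsection{Notations}

A subscript $n$ on $W$, $R$ or a scheme means reduction modulo $p^n$, and $\Xbar=X\times_R\Rbar$. We write $\gamma_m$ for divided powers and $A\langle z\rangle$ for a divided power polynomial ring. Filtrations are constant in degrees $\le0$. The symbol $[A\to B]$ denotes the mapping fiber. A complex \emph{lies in degrees $\ge m$} if its cohomology vanishes below $m$.

\section{Sen modules and associated Galois representations}\label{s-Sen}

\subsection{The Sen operator}

A \emph{$\delta$-pair} $(P,J)$ consists of a $p$-complete, $p$-torsion free ring $P$ with a Frobenius lift $\varphi(a)=a^p+p\delta(a)$, and an ideal $J=(f_1,\dots,f_c)$ whose generators form a regular sequence in $P/p$. We allow an element of $1+J$ to be inverted first, since this changes none of the envelopes below.

Let $D$ be the $p$-completed divided power envelope of $J$, with its filtration by the closed divided power ideals $\rF^jD$. Recall that $D$ is $p$-torsion free, that $\gr D$ is the divided power polynomial ring on the $f_l$ over the $p$-torsion free ring $P/J$, and that
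\[
D/p=\bigl(P/(p,f_1^p,\dots,f_c^p)\bigr)\langle z_1,\dots,z_c\rangle,\qquad z_l=f_l^p/p .
\]
Here $\gamma_b(z_l)$ is a unit multiple of $\gamma_{pb}(f_l)$. By \cite[Cor.~2.39]{BS}, $D$ is the $p$-completion of the $\delta$-ring obtained from $P$ by freely adjoining the elements $\varphi(f_l)/p$. Write $\varphi_j=p^{-j}\varphi$. From $\varphi(\gamma_m(f_l))=\frac{p^m}{m!}\varphi_1(f_l)^m$ we get
\begin{equation}\label{eq-div}
\varphi(\rF^jD)\subset p^jD\quad(j\le p-1),\qquad\varphi(\rF^{p+1}D)\subset p^pD .
\end{equation}

\begin{lemma}\label{lem-Theta}
There is a unique $P$-linear derivation $\Theta$ of $D/p$ satisfying \eqref{eq-Theta}. It is functorial in $(P,J)$ and has the following properties.
\begin{enumerate}
\item $\Theta(\delta(a))=-a^{p-1}\Theta(a)$ for $a\in D$, and $\Theta(\varphi_1(y))=-\varphi_1(y)$ for $y\in\rF^1D$.
\item $\Theta=-\sum_l\varphi_1(f_l)\,\partial/\partial z_l$. In particular $\Theta(\rF^jD)\subset\rF^{j-p}D/p$.
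\item Let $x\in\rF^rD$. Then $(\Theta+r)\varphi_r(x)$ is zero if $r\le p-2$, and equals $\varphi((\Theta+r)x)$ if $r=p-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $P$-algebra $D/p$ is generated by the iterates of $\gamma_p$ on the $f_l$. This gives uniqueness and functoriality.

For existence, give $D[\epsilon]/(\epsilon^2)$ the Frobenius lift with $\varphi(\epsilon)=0$. Then $\delta(a+\epsilon b)=\delta(a)-\epsilon a^{p-1}b$, so $\delta$ descends to $D\oplus\epsilon D/p$. By the universal property there is a map of $\delta$-$P$-algebras $D\to D\oplus\epsilon D/p$ sending $\varphi_1(f_l)$ to $(1-\epsilon)\varphi_1(f_l)$. It has the form $1+\epsilon\Theta$, and compatibility with $\delta$ is the first formula in (1). The second holds for $y=f_l$ by construction. It follows for all $y$, because $\Theta\varphi=0$ and $\varphi_1(\rF^2D)\subset pD$. Applying $\Theta$ to $(p-1)!\,\gamma_p(y)=\varphi_1(y)-\delta(y)$ now gives \eqref{eq-Theta}.

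For $y\in\rF^2D$ the last term of \eqref{eq-Theta} vanishes, so $\Theta(\gamma_b(y))=\gamma_{b-1}(y)\Theta(y)$ for all $b$. Since $\Theta(z_l)=-\varphi_1(f_l)$, this proves (2).

For (3), first let $x=af^I$ with $a\in D$ and $|I|=r$. Then $(\Theta+r)\varphi_r(x)=0$ by (1). If $r\le p-2$ we are done, as $\varphi_r(\rF^{r+1}D)\subset pD$. If $r=p-1$, then $\rF^rD$ is spanned by such elements, by $\rF^{p+1}D$, and by the $az_l$. In the first two cases $(\Theta+r)x\in\rF^1D/p$, and both sides vanish by \eqref{eq-div}. For $x=az_l$ we have $\varphi_r(x)\equiv(a\varphi_1(f_l))^p$, and both sides equal $-(a\varphi_1(f_l))^p$.
\end{proof}

\subsection{Relative period rings}\label{ss-period}

The $p$-completion of $\Rbar$ is perfectoid. Let $\bA=W(\Rbar^\flat)$, with its surjection $\theta$ onto that completion. Following \cite[\S2.1]{LMP}, we make $\bA$ an $R$-algebra by $t_j\mapsto[(1+t_j)^\flat]-1$. This is compatible with $\varphi$ and $\theta$. Let $\varepsilon\in\Rbar^\flat$ be a generator of $\Z_p(1)$ and put
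\[
\mu=[\varepsilon]-1,\qquad\xi=\mu/\varphi^{-1}(\mu),\qquad\wt\xi=\varphi(\xi),\qquad\Lambda=\bA/(p,\xi^p).
\]
Then $\ker\theta=(\xi)$ and $\mu^{p-1}\equiv\xi^p\bmod p$. The map $\theta\varphi^{-1}$ identifies $\Lambda$ with $\Rbar/p$. It sends $\xi$ to an element $\varpi\in\Z_p[\zeta_{p^2}]$ of valuation $1/p$.

The ring $\Ac$ is the envelope of the $\delta$-pair $(\bA,(\xi))$, so $\Ac/p=\Lambda\langle z\rangle$ with $z=\xi^p/p$. The elements $\delta_0=\delta(\xi)\in\bA$ and $\kappa=\wt\xi/p=z+\delta_0\in\Ac$ are units. We have $\bt\coloneqq\log[\varepsilon]=\lambda\mu$ for a unit $\lambda$ of $\Ac$. Hence $\bt^{p-1}\in p\Ac$ and $\bt^{p-2}\notin p\Ac$. The equation $\varphi(\bt)=p\bt$ gives $\lambda=\kappa\varphi(\lambda)$, and so $\Theta(\lambda)=-\lambda$. For a Sen module $M$ and $x\in\Mbar$ it follows that
\begin{equation}\label{eq-twist}
(\Theta+r)(\lambda^rx)=\lambda^r\Theta(x),\qquad p^{-r}\varphi(\lambda^rx)=\lambda^r\psi_r(x),
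\end{equation}
where $\psi_r=\wt\xi^{-r}\varphi$.

\subsection{The functor $\Syn_r$}

We give $\Mbar$ the completed tensor product filtration. As in \cite[\S2.3]{LMP}, an element $g\in G_R$ acts by
\begin{equation}\label{eq-Taylor}
g(a\otimes m)=\sum_Ig(a)\prod_j\gamma_{I_j}(gt_j-t_j)\otimes\nabla(\partial)^I(m),
\end{equation}
where $gt_j-t_j\in\mu\bA$ is computed in $\bA$. A \emph{filtered quasi-isomorphism} is a map of complexes of Sen modules which is a quasi-isomorphism on each $\rF^j$.

\begin{lemma}\label{lem-invariance}
The functor $\Syn_r$ takes filtered quasi-isomorphisms of complexes of $r$-admissible Sen modules to quasi-isomorphisms.
\end{lemma}

\begin{proof}
The complex $\rF^j\Cbar/p^n$ has a finite filtration with graded pieces
\begin{equation}\label{eq-pieces}
(\rF^{j-a}\Ac/p^n)\otimes_R\gr^aC\quad(0\le a<j),\qquad(\Ac/p^n)\otimes_R\rF^jC .
\end{equation}
These are derived tensor products, since the terms of $\gr^aC$ and $\rF^jC$ are flat and $R$ is regular. So a filtered quasi-isomorphism induces quasi-isomorphisms on $\rF^j\Cbar/p^n$ and on $\rF^j\Cbar$. Now use the exact sequences $0\to\rF^j\cK_r(C)\to\rF^j\Cbar\to\rF^{j-p}\Cbar/p\to0$ for $j=0,r$.
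\end{proof}

\subsection{The complex $C(X)$}\label{ss-CX}

An \emph{atlas} is a finite affine open cover $\{U_\alpha\}$ of $X$, with closed immersions of the $U_\alpha$ in affine spaces over $R$, such that $\Omega^1_{U_\alpha/R}$ and the conormal module of $U_\alpha$ are free. Standard smooth presentations give an atlas.

Embed $U_{\alpha_0}\cap\dots\cap U_{\alpha_q}$ in the product $\Spec R[x]$ of the corresponding $q+1$ affine spaces, with ideal $J$. The module $J/J^2$ is an extension of free modules, so it is free. After inverting an element of $1+J$, the ideal $J$ is therefore generated by the components $f_1,\dots,f_c$ of a smooth map to $\mathbb A^c_R$. Let $P$ be the $p$-completion of $R[x^{1/p^\infty}]$, with $\varphi(x^a)=x^{pa}$. Then $(P,JP)$ is a $\delta$-pair. The derivations $\partial/\partial t_j$ that kill all $x^a$ extend to its envelope $D$, and with Lemma \ref{lem-Theta} they make $D$ a Sen module.

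Let $C^q$ be the product of these rings $D$ over all $(\alpha_0,\dots,\alpha_q)$. We obtain a cosimplicial Sen module, and $C=C(X)$ is the associated complex.

The schemes $\coprod\Spec P/(p^n,J)$ form the \v Cech nerve of a limit of syntomic covers of $X_n$, and $D/p^n$ is the final object of the crystalline site of $P/(p^n,J)$ over $R_n$. By syntomic descent (\cite[II.1]{FM}, \cite[\S4]{LMP}),
\[
\rF^jC/p^n\simeq\mathrm R\Gamma_\cris(X_n/R_n,J^{[j]}),
\]
compatibly with $\nabla$ and with $\varphi_j$ for $j\le p-1$. In particular $\rF^jC\simeq\mathrm R\Gamma(X,\Omega^{\ge j}_{X/R})$ is a perfect complex. The construction is functorial for maps of atlases that send coordinates to coordinates. Two atlases are compared through their union, and every morphism of schemes extends to a map of suitable atlases. So $C(X)$ is well defined and functorial up to filtered quasi-isomorphism.

\section{Fontaine--Laffaille data in degree $p-1$}\label{s-FL}

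We use the following facts from \cite[\S\S2.2--2.3]{LMP}. Let $M$ be a finite $R_n$-module with data $(\rF^jM,\varphi_j,\nabla)$ as for $M^i$, with $\rF^pM=0$. Let $\wt M$ be the cokernel of
\[
\vartheta\colon\bigoplus_{j=1}^{p-1}\rF^jM\to\bigoplus_{j=0}^{p-1}\rF^jM,
\]
where $\vartheta$ sends $x\in\rF^jM$ to $(x,-px)\in\rF^{j-1}M\oplus\rF^jM$. Then $M$ is a Fontaine--Laffaille module when $\sum\varphi_j\colon\varphi^*\wt M\to M$ is bijective. These modules form an abelian category, and each is a sum of modules $R/p^a$ with a basis adapted to the filtration. For $r\le p-2$, the functor $T_\cris$ is exact on $\MF_\nabla^{[0,r]}(R)$, and $\varphi_r-1\colon\rF^r(\Ac\otimes M)\to\Ac\otimes M$ is onto.

\subsection{The Fontaine--Laffaille property}

The proof in \cite{LMP} compares two fibers through their \'etale cohomology, and this is not available in degree $p-1$. We count lengths over Artinian quotients of $R$ instead, as Deligne and Illusie do modulo $p$ in \cite[\S4.1]{DI}.

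\begin{proposition}\label{prop-FL}
Let $i\le p-1$.
\begin{enumerate}
\item $M^i$ belongs to $\MF_\nabla^{[0,i]}(R)$.
\item $\rH^i(\rF^jC/p^n)\to\rH^i(\gr^jC/p^n)$ is onto for $j\le p-2$.
\item Let $B$ be $\rF^jC$ with $j\le p-1$, or $\gr^jC$ with $j\le p-2$. Then $B\simeq(R\otimes_WB')\oplus B''$, where $B'$ is a perfect complex over $W$ and $B''$ is a bounded complex of free $R$-modules with terms in degrees $\ge p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\vartheta$ for $C$ by the same formula. Let $\wt C$ be its cone, and let $\Phi=\sum\varphi_j\colon\varphi^*\wt C\to C$. Up to a Frobenius twist, $\Phi\otimes^{\mathbb L}_Rk$ is the map on hypercohomology induced by
\[
\bigoplus_{j\le p-2}\Omega^j_{X_k}[-j]\oplus\Omega^{\ge p-1}_{X_k}\longrightarrow\Omega^\bullet_{X_k}.
\]
On cohomology sheaves this is the inverse Cartier operator \cite[II.2]{FM}. It is bijective in degrees $\le p-2$. In degree $p-1$ its source is the sheaf of closed forms, and it is injective. Hence the perfect complex $\mathrm{Cone}(\Phi)$ has Tor-amplitude in degrees $\ge p-1$.

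For a perfect complex $B$ and an $R$-module $L$ of finite length, let $h^i(B,L)$ be the length of $\rH^i(B\otimes^{\mathbb L}L)$. Let $L^{(m)}$ be $L$ with $R$ acting through $\varphi^m$. We have shown that $\rH^i(\Phi\otimes L)$ is injective, so
\[
h^i(\wt C,L^{(1)})\le h^i(C,L).
\]
The long exact sequence of $\vartheta$ gives
\[
h^i(\wt C,L)=h^i(C,L)+\operatorname{length}\ker\rH^i(\vartheta\otimes L)+\operatorname{length}\ker\rH^{i+1}(\vartheta\otimes L).
\]
Therefore
\begin{equation}\label{eq-chain}
h^i(\wt C,L)\ge h^i(C,L)\ge h^i(\wt C,L^{(1)})\ge h^i(C,L^{(1)})\ge\cdots.
\end{equation}

Take $L=R_n/(t_1,\dots,t_d)^a$. It is an iterated extension of, say, $e$ copies of $W_n$. Thus $h^i(B,L)\le e\,h^i(B,W_n)$ for every $B$. On the other hand $L^{(m)}\simeq W_n^{\oplus e}$ for large $m$. So all terms of \eqref{eq-chain} are equal. It follows that $\rH^i(\Phi\otimes L)$ is bijective for $i\le p-1$, and that $\rH^i(\vartheta\otimes L)$ is injective for $i\le p$. Pass to the limit over $a$. As $\varphi$ is flat on $R$, we get $\varphi^*\wt{M^i}\simeq M^i$. Also $\rF^jM^i=0$ for $j>i$. This proves (1).

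The map $\rH^i(\rF^jC\otimes L)\to\rH^i(\rF^{j-1}C\otimes L)$ is injective for $i\le p$ and $j\le p-1$, because an element of order $p$ in its kernel would be killed by $\vartheta$. This gives (2). It also gives, for $i,j\le p-1$,
\[
h^i(C,L)=h^i(\rF^jC,L)+\sum_{j'<j}h^i(\gr^{j'}C,L),
\]
and the same with $W_n$ in place of $L$. Hence $h^i(B,L)=e\,h^i(B,W_n)$ for each $B$ in (3). This equality forces $\rH^i(B\otimes L)\to\rH^i(B\otimes W_n)$ to be onto. In the limit, $\rH^i(B/p^n)\to\rH^i(B\otimes W_n)$ is onto for all $n$, and so is $\rH^i(B)\to\rH^i(B\otimes W)$.

Represent $B$ by a bounded complex of finite free modules. Choose bases in which $\rd^i\otimes W$ is diagonal, so that $\rd e_l=p^{a_l}e'_l$ or $\rd e_l=0$. By the surjectivity just proved, $e_l$ lifts to a cocycle of $B/p^{a_l}$, or of $B$, respectively. In the first case $p^{-a_l}\rd$ of the lift is a lift of $e'_l$. So for each $i\le p-1$ there are bases in which $\rd^i$ is diagonal, with entries zero or powers of $p$. Splitting off these elementary complexes proves (3).
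\end{proof}

This proves Theorem \ref{thm-boundary} (1).

\subsection{The Fontaine--Messing complex}

For $r\le p-1$ put
\[
\FM_r=\bigl[\rF^r\Cbar\xrightarrow{\varphi_r-1}\Cbar\bigr].
\]

\begin{lemma}\label{lem-onto}
For $M\in\MF_\nabla^{[0,p-2]}(R)$, the map $\varphi_{p-1}-1\colon\rF^{p-1}(\Ac\otimes M)\to\Ac\otimes M$ is onto.
\end{lemma}

\begin{proof}
By d\'evissage we may assume $pM=0$. Choose an adapted basis $e_1,\dots,e_m$, with $e_l$ of weight $p-1-n_l$. Then $1\le n_l\le p-1$, and the elements $e'_l=\varphi_{p-1-n_l}(e_l)$ form another basis. Work modulo the image of $\varphi_{p-1}-1$. For $y\in\Lambda\otimes M$ we have $\gamma_b(z)y\equiv0$ if $b\ge2$, and $zy\equiv\delta_0^p\varphi_0(y)$. So it is enough to show that every $y\in\Lambda\otimes M$ is congruent to zero.

For $x_l\in\Lambda$ we have
\[
\varphi_{p-1}\Bigl(\sum\xi^{n_l}x_le_l\Bigr)=\sum(\delta_0+z)^{n_l}x_l^pe'_l .
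\]
Remove $z$ by the congruences above. We are reduced to solving, in $\Lambda=\Rbar/p$, a system
\[
A_1x^{(p)}+A_2x^{(p^2)}-A_0x=y,
\]
where $A_1$ is invertible, $A_0=\mathrm{diag}(\varpi^{n_l})$, and the powers are taken coordinatewise.

Lift the coefficients to a finite normal $R$-algebra $R'\subset\Rbar$ that contains $\varpi$. It is a complete local ring. The lifted system defines a closed subscheme of $\mathbb A^m_{R'}$. Its closed fiber is finite and nonempty, because $w\mapsto A_1w+A_2w^{(p)}$ is an \'etale endomorphism of $\mathbb G_a^m$. The local ring $R''$ at a point of that fiber is finite over $R'$. It is flat, since it is cut out by $m$ equations. The Jacobian matrix has the form $-A_0(1+\varpi A')$, so $R''[\frac1p]$ is finite \'etale over $R'[\frac1p]$. Hence $R''$ maps to $\Rbar$ over $R'$, and this gives a solution.
\end{proof}

\begin{proposition}\label{prop-FM}
If $i\le r\le p-2$ or $i=r=p-1$, then $\rH^i(\FM_r/p^n)=T_\cris(M^i)(r)$.
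\end{proposition}

\begin{proof}
Let $B$ be as in Proposition \ref{prop-FL} (3) and let $i'\le p-1$. Then $\rH^{i'}(B/p^n)$ is a sum of modules $R/p^a$, and $\rH^{i'}(A\otimes B/p^n)=A\otimes\rH^{i'}(B/p^n)$ for every $p$-torsion free $R$-module $A$.

Filter $\Cbar/p^n$ by the $(\Ac/p^n)\otimes\rF^aC$ with $a\le r$. The induced filtration on $\rF^r\Cbar/p^n$ has the graded pieces \eqref{eq-pieces}. By Proposition \ref{prop-FL} (2), both spectral sequences degenerate in total degrees $\le p-1$. The map between them is injective in these degrees, as the $\Ac/\rF^j\Ac$ are $p$-torsion free. Hence
\[
\rH^{i'}(\Cbar/p^n)=\Ac\otimes M^{i'},\qquad\rH^{i'}(\rF^r\Cbar/p^n)=\rF^r(\Ac\otimes M^{i'}).
\]
Finally, $\varphi_r-1$ is onto in degree $i-1$. This was recalled above for $r\le p-2$, and it is Lemma \ref{lem-onto} for $r=p-1$.
\end{proof}

\section{Construction of the comparison map}\label{s-comp}

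\subsection{Prismatic envelopes}

Let $(P,J)$ be one of the $\delta$-pairs of \S\ref{ss-CX}, with envelope $D$. Let $\bP$ be the $(p,\xi)$-completion of $\bA\otimes_RP$. It is a perfect $\delta$-ring, and $S=\bP/(\xi,f_1,\dots,f_c)$ is $p$-torsion free and quasiregular semiperfectoid.

The ring $\Dbar=\Ac\ctens_RD$ is the envelope of the $\delta$-pair $(\bP,\ker(\bP\to S))$. By functoriality its Sen operator is $\Theta\otimes1+1\otimes\Theta$. The group $G_R$ acts on this pair through $\bA$, fixing the $x^a$. By Taylor's formula, the induced action on $\Dbar$ is \eqref{eq-Taylor}. In particular it commutes with $\Theta$.

Consider the prismatic envelope and its Nygaard filtration
\[
\Delta=\bP\bigl\{\varphi(f_1)/\wt\xi,\dots,\varphi(f_c)/\wt\xi\bigr\}^\wedge,\qquad N^j=\{x\in\Delta\mid\varphi(x)\in\wt\xi^j\Delta\}.
\]
The ring $\Delta$ is the Frobenius twist of the prismatic cohomology of $S$ over $\bA$. We need two facts about it.
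\begin{itemize}
\item $\Delta$ is $(p,\xi)$-completely flat over $\bA$, and its formation commutes with base change of prisms \cite[Prop.~3.13]{BS}. Hence $\Delta\ctens_\bA\Ac=\Dbar$, and $\Delta/\xi$ is the envelope $D'=(\bA/\xi)\ctens_RD$.
\item The map $\psi_j$ identifies $N^j/N^{j+1}$ with the $j$-th step of the conjugate filtration of $\Delta/\wt\xi$ \cite[Thm.~12.2]{BS}. That filtration has graded pieces $\Gamma^a_S(S^c)$. So $N^j/N^{j+1}$ is free over $S$ of rank $\rho_j=\binom{j+c}{c}$.
\end{itemize}

By Lemma \ref{lem-Theta} (1), the kernel of $\Theta\colon\Dbar\to\Dbar/p$ is a closed $\delta$-subring. It contains $\bP$ and the elements $\varphi(f_l)/\wt\xi=\varphi_1(f_l)/\varphi_1(\xi)$. So $\Theta$ kills the image of $\Delta$. With $\Delta_\Lambda=\Delta/(p,\xi^p)$ we obtain
\begin{equation}\label{eq-structure}
\Dbar/p=\Delta_\Lambda\langle z\rangle,\qquad\Theta=-\kappa\,\partial/\partial z .
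\end{equation}

The next lemma is a form of the comparison of the Nygaard and Hodge filtrations in \cite{LL25,BL}. The lifts of divided powers in its proof are like those of \cite{AKN}.

\begin{lemma}\label{lem-fil}
For all $j$:
\begin{enumerate}
\item $N^j$ is the preimage of $\rF^j\Dbar$ in $\Delta$, and $N^j/\xi N^{j-1}=\rF^jD'$;
\item $\Theta(\rF^j\Dbar)=\rF^{j-p}\Dbar/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G^j$ be the preimage of $\rF^j\Dbar$. Both $G^j$ and $N^j$ are $p$-saturated and $p$-adically closed. If $y\in G^j\cap N^j$, then
\[
y'=\bigl(y^p-\xi^{pj}\psi_j(y)\bigr)/p
\]
lies in $\Delta$, because $y^p\equiv\varphi(y)\bmod p$. By saturation it lies in $G^{pj}\cap N^{pj}$. Its image in $D'$ is $y^p/p$. Iterating this from $y=f_l$ and taking products, we lift each $\gamma_I(f)\in D'$ to $G^{|I|}\cap N^{|I|}$. So $G^j\cap N^j$ and $G^j$ both map onto $\rF^jD'$.

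If $\xi y\in N^j$, then $y\in N^{j-1}$. The same holds for $G^j$, since $\xi$ is a nonzero divisor in $\gr\Dbar$. Therefore
\[
0\to G^{j-1}\xrightarrow{\ \xi\ }G^j\to\rF^jD'\to0
\]
is exact, and so is the analogous sequence for $G^j\cap N^j$. By induction $G^j\subset N^j$, and $G^j/G^{j+1}$ is free over $S$ of rank $\rho_j$. Suppose that $G^j=N^j$. Then $G^j/G^{j+1}\to N^j/N^{j+1}$ is a surjection of free modules of the same finite rank, so $G^{j+1}=N^{j+1}$.

(2) Let $E^j\subset\rF^j\Dbar/p$ be the sum of the images of the $N^{j-pb}\gamma_b(z)$ for $b\ge0$. Then $E^j/E^{j+1}$ is a quotient of
\[
\bigoplus_b\gr_N^{j-pb}\big/\bigl(p\gr_N^{j-pb}+\xi^p\gr_N^{j-pb-p}\bigr).
\]
By (1) this module is free over $S/p$, and its rank telescopes to $\rho_j$. This is also the rank of $\gr^j\Dbar$. The same induction as in (1) shows that $E^j=\rF^j\Dbar/p$. By \eqref{eq-structure}, $\Theta(E^j)=\kappa E^{j-p}=E^{j-p}$.
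\end{proof}

\subsection{Construction of the comparison map, Part 1}

\begin{proposition}\label{prop-key}
Let $r\le2p-3$. Then $D$ is $r$-admissible, and multiplication by $\lambda^r$ is a quasi-isomorphism
\[
\bigl[N^r\xrightarrow{\psi_r-1}\Delta\bigr]\longrightarrow\Syn_r(D).
\]
\end{proposition}

\begin{proof}
By \eqref{eq-twist} we may work with $\cK=\cK_0(D)$ and $\psi_r$ in place of $\cK_r(D)$ and $p^{-r}\varphi$. Let $\cI=\rF^{2p}\Ac\ctens_RD$. It is the closed ideal of $\Dbar$ generated by the $\gamma_b(z)$ with $b\ge2$, and it is $p$-saturated. We have $\varphi(z)=p^{p-1}\kappa^p$, and $(p-1)b-v_p(b!)\ge2p-2$ for $b\ge2$. Hence $\varphi(\cI)\subset p^{2p-2}\Dbar$. Since $r\le2p-3$, this gives
\begin{equation}\label{eq-kill}
\psi_r(p\cI)\subset p^2\Dbar\subset p\cK .
\end{equation}

In sums inside $\Dbar$ we write $\Delta$ and $N^r$ for their images. By \eqref{eq-structure} we have $\cK=\Delta+p\Dbar$, and by completeness $\Dbar=\Delta+\Delta z+\cI$. As $pz=\xi^p$ and $\cI\subset\rF^r\Dbar$, Lemma \ref{lem-fil} (1) yields
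\begin{equation}\label{eq-K}
\cK=\Delta+p\cI,\qquad\rF^r\cK=N^r+p\cI,\qquad\cK/\rF^r\cK=\Delta/N^r .
\end{equation}
So $\psi_r(\rF^r\cK)\subset\cK$. Together with Lemma \ref{lem-fil} (2) and the equivariance of $\Theta$, this shows that $D$ is $r$-admissible.

We now compute $\cK/p$. It is an extension of $\cK/p\Dbar=\Delta_\Lambda$ by
\[
p\Dbar/p\cK=\bigoplus_{b\ge1}\Delta_\Lambda\cdot p\gamma_b(z).
\]
The summand with $b=1$ is the image of $\xi^p\Delta$. The sum $\cI'$ of the others is the image of $p\cI$. Therefore
\begin{equation}\label{eq-Kmodp}
\cK/p=\Delta/(p,\xi^{2p})\oplus\cI' .
\end{equation}

Both complexes in the statement have $p$-complete, $p$-torsion free terms, so we may reduce modulo $p$. As $\Delta/N^r$ is $p$-torsion free, we have $N^r/p\subset\Delta/p$ and $\rF^r\cK/p\subset\cK/p$. The source then has the subcomplex $[\xi^{2p}\Delta/p\to\xi^{2p}\Delta/p]$, and the target has the subcomplex $[\cI'\to\cI']$. By \eqref{eq-K} and \eqref{eq-Kmodp}, our map identifies the two quotient complexes.

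The second subcomplex is acyclic, since $\psi_r$ vanishes on it by \eqref{eq-kill}. On the first we have $\psi_r(\xi^ay)=\xi^{p(a-r)}\varphi(y)$, and $p(a-r)>a$ for $a\ge2p$. So $\psi_r$ is topologically nilpotent there, and this subcomplex is acyclic too.
\end{proof}

Let $\Delta^\bullet$ be the cosimplicial ring formed by the $\Delta$'s of an atlas. For any $r\ge0$ put
\[
\Z_p(r)_X=\bigl[N^r\Delta^\bullet\xrightarrow{\psi_r-1}\Delta^\bullet\bigr].
\]
Let $g\in G_R$ act on it by $x\mapsto(\chi(g)\mu/g\mu)^rg(x)$, where $\chi$ is the cyclotomic character. As $g\lambda/\lambda=\chi(g)\mu/g\mu$, Proposition \ref{prop-key} gives a $G_R$-equivariant quasi-isomorphism
\begin{equation}\label{eq-part1}
\lambda^r\colon\Z_p(r)_X\xrightarrow{\ \sim\ }\Syn_r(C(X))\qquad(r\le2p-3).
\end{equation}

\subsection{Construction of the comparison map, Part 2}

By quasisyntomic descent, $\Delta^\bullet$ computes the Frobenius twist of the prismatic cohomology of the $p$-completion of $\Xbar$, with its Nygaard filtration. The same holds for each affine open $U\subset X$. We write $\Delta(U)$ for the resulting complex and $\overline U=U\times_R\Rbar$. By \cite[Thms.~6.3, 15.3 and 9.1]{BS}:
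\begin{enumerate}
\item[(a)] $\rH^j(\Delta(U)/\wt\xi)$ is the $p$-completion of $\Omega^j_{\overline U/\Rbar}$, where $\bA/\xi\simeq\bA/\wt\xi$ through $\varphi$;
\item[(b)] $\psi_j$ identifies $\gr^j_N\Delta(U)$ with $\tau_{\le j}(\Delta(U)/\wt\xi)$;
\item[(c)] the fiber of $\varphi-1$ on $(\Delta(U)/p^n)[1/\xi]$ is the \'etale cohomology of $\Spec\cO(\overline U)^\wedge[\frac1p]$ with coefficients in $\Z/p^n$.
\end{enumerate}
The complexes in (c) glue to $\mathrm R\Gamma_\et(X_{\Rbar[1/p]},\Z/p^n)$. Indeed, completion may be replaced by henselization along $p$ \cite[Thm.~6.11]{BM21}. By \cite{Gabber}, the glued complex is then the cohomology of $\Xbar_1$ with coefficients in the nearby cycles. Proper base change over the henselian pair $(\Rbar,(p))$ gives the claim.

Multiplication by $\mu^{-r}$ turns $\psi_r$ into $\varphi$, and $\mu$ is invertible in $(\bA/p^n)[1/\xi]$. So it defines a $G_R$-equivariant map
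\begin{equation}\label{eq-part2}
\Z_p(r)_X/p^n\longrightarrow\mathrm R\Gamma_\et(X_{\Rbar[1/p]},\Z/p^n(r)).
\end{equation}
For $d=0$ the next statement follows from \cite[Thm.~10.1]{BMS2}; see also \cite{BM23}. We need degrees $r$ and $r+1$ over $\Rbar$, so we give a proof.

\begin{proposition}\label{prop-etale}
For every $r\ge0$, the map \eqref{eq-part2} is bijective on $\rH^i$ for $i\le r$ and injective on $\rH^{r+1}$.
\end{proposition}

\begin{proof}
We must show that the cone lies in degrees $\ge r+1$. We may assume $n=1$ and replace $X$ by an affine open $U$. Put $\cO=\bA/p$, $\cD=\Delta(U)/p$ and $\cN=N^r\Delta(U)/p$, and let $\iota\colon\cN\to\cD$ be the natural map.

By Lemma \ref{lem-fil} (1) we have $N^j\Delta(U)\simeq\xi N^{j-1}\Delta(U)$ for large $j$, so the Nygaard filtration is complete. Filter the source of $\psi_r\colon\cN\to\cD$ by the $N^{r+j}$ and its target by the powers of $\wt\xi$. By (a) and (b),
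\begin{equation}\label{eq-cone}
\cE=\mathrm{Cone}(\psi_r\colon\cN\to\varphi_*\cD)\ \text{ lies in degrees }\ge r+1 .
\end{equation}

For $a\in p^{\Z}$, let $\cN_a$ and $\cD_a$ be the derived tensor products of $\cN$ and $\cD$ with $\xi^{-a}\cO/\cO$. Put
\[
Z_a=\bigl[\cN_a\xrightarrow{\psi_r-\iota}\cD_{pa}\bigr].
\]
The cone of \eqref{eq-part2} is $\varinjlim_{a\to\infty}Z_a$. On $Z_{pa}/Z_a$ the map $\iota$ vanishes. So this quotient is $(\cE\otimes^{\mathbb L}\cO/\xi^{(p-1)a})[-1]$, which lies in degrees $\ge r+1$. Hence $\rH^i(Z_a)$ is independent of $a$ for $i\le r$.

Now let $a\le1$. By \eqref{eq-cone}, $\psi_r\colon\rH^i(\cN_a)\to\rH^i(\cD_{pa})$ is bijective for $i<r$ and injective for $i=r$. By Lemma \ref{lem-fil} (1), $\iota$ modulo $\xi$ factors through $\Omega^{\ge r}_{\overline U/\Rbar}/p$, a complex of flat $\Rbar/p$-modules. So $\iota$ is zero on $\rH^i(\cN_a)$ for $i<r$. It follows that $\rH^i(Z_a)=0$ for $i<r$, and that
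\[
\rH^r(Z_a)\hookrightarrow\rH^r(\cN_a)\overset{\psi_r}{\hookrightarrow}\rH^r(\cD_{pa})\hookrightarrow\rH^r(\cD_p)\simeq\Omega^r_{\overline U/\Rbar}/p .
\]
The third map is injective because, by (a), the cohomology of $\cD/\xi^p$ is flat over $\Lambda$. These maps are compatible with changing $a$, and the image is killed by $p^a$. So $\rH^r(Z_1)$ embeds in the submodule of $\Omega^r_{\overline U/\Rbar}/p$ killed by every $p^{1/p^m}$.

This submodule is zero. As $\Omega^r$ is projective, it is enough to treat $\cO(\overline U)/p$. An element $y\in\cO(\overline U)$ lies in a noetherian normal ring $A=\cO(U)\otimes_RR'$, with $R'\subset\Rbar$ finite and normal over $R$. If the class of $y$ is killed by every $p^{1/p^m}$, then $p(y/p)^{p^m}\in A$ for all $m$. Taking valuations at the primes of height one, we find $y/p\in A$.
\end{proof}

\subsection{Proof of the main theorem (Theorem \ref{thm-main})}

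Part (1) follows from \S\ref{ss-CX} and Proposition \ref{prop-key}. Part (2) follows from \eqref{eq-part1} and Proposition \ref{prop-etale}; both maps are functorial in the atlas.

For $r\le p-1$, Lemma \ref{lem-Theta} (3) and admissibility give an exact sequence of complexes
\begin{equation}\label{eq-SynFM}
0\to\Syn_r(C)\to\FM_r\xrightarrow{\Theta+r}\bigl[\Cbar/p\to\Cbar/p\bigr]\to0 .
\end{equation}
The map in the last term is $-1$ if $r\le p-2$, and $\varphi-1$ if $r=p-1$. In the first case that term is acyclic, so (3) follows from Proposition \ref{prop-FM}. \qed

\subsection{Proof of Theorem \ref{thm-boundary} (2)}

Frobenius is topologically nilpotent on the kernel of $\Delta/p\to S/p$, and it is zero on the kernel of $\Dbar/p\to S/p$. So $\Z_p(0)_X/p$ and $Y=[\Cbar/p\xrightarrow{\varphi-1}\Cbar/p]$ are both quasi-isomorphic to the Artin--Schreier complex of $\Xbar_1$. By d\'evissage, $\Z_p(0)_X/p^n$ computes $\mathrm R\Gamma_\et(\Xbar_1,\Z/p^n)$. The ring $\Rbar$ is strictly henselian with residue field $\bar k$, so proper base change gives $\rH^j(\Z_p(0)_X/p^n)=\rH^j_s$. For $r=0$ the map \eqref{eq-part2} comes from the unit map of $\Z/p^n$ to the nearby cycles. It therefore induces $\spe^j$.

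Let $c_0=(\Theta-1)(\bt^{p-1}/p)\in\Ac/p$. By Lemma \ref{lem-Theta} (3) we have $c_0^p=c_0$. As $\Ac/p$ is local, $c_0\in\Fp$. Apply \eqref{eq-Kmodp} with $D=R$. Since $\mu^{p-1}\notin(p,\xi^{2p})$, it shows that $\mu^{p-1}/p\notin\cK$. Hence $c_0\ne0$.

Using \eqref{eq-SynFM}, we obtain a commutative diagram with exact rows
\[
\xymatrix{
0\ar[r]&\Z_p(0)_X\ar[r]^{p}\ar[d]^{\bt^{p-1}}&\Z_p(0)_X\ar[r]\ar[d]^{\bt^{p-1}/p}&\Z_p(0)_X/p\ar[r]\ar[d]^{c_0}&0\\
0\ar[r]&\Syn_{p-1}(C)\ar[r]&\FM_{p-1}\ar[r]^-{\Theta-1}&Y\ar[r]&0 .}
\]
It is $G_R$-equivariant once the bottom row is twisted by $(1-p)$. The right arrow is a quasi-isomorphism, so the left square is a homotopy pushout. Take its long exact sequence modulo $p^n$, and apply Propositions \ref{prop-FM}, \ref{prop-key} and \ref{prop-etale}. We get an exact sequence
\[
\rH^{p-1}_s\xrightarrow{(\spe,-p)}\rH^{p-1}_\eta\oplus\rH^{p-1}_s\to T_\cris(M^{p-1})\to\rH^p_s\xrightarrow{(\spe,-p)}\rH^p_\eta\oplus\rH^p_s .
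\]

It remains to show that $\ker\spe^{p-1}=0$ and that $p\ker\spe^p=0$. These kernels can only grow on passing to the fiber over $W(\bar k)$, so we may assume $d=0$ and $k=\bar k$. In that case the statements are due to Li and Liu \cite{LL23}; here is a short proof. The map $\varphi-1$ is onto on $M^{j-1}$, so $\rH^j_s\subset M^j$. Let $u\in\ker\spe^j$. By Proposition \ref{prop-etale}, $\mu^{j-1}u$ vanishes in $\rH^j(\Z_p(j-1)_X/p^n)$. Hence $\bt^{j-1}\otimes u=0$ in $\Ac\otimes_WM^j$. Each of $\bt^{p-2}$ and $\bt^{p-1}/p$ is nonzero modulo $p$, so it belongs to a basis of the free $W_n$-module $\Ac/p^n$. Thus $u=0$ if $j=p-1$, and $pu=0$ if $j=p$. \qed

\section{Applications}\label{s-app}

In this section $R=W$. Then $\cO=\bA/p$ is a valuation ring with algebraically closed fraction field, and we normalize its valuation by $v(\xi)=1$. The complex $\Delta^\bullet$ is perfect over $\bA$, and we now put $\cD=\Delta^\bullet/p$. The \'etale comparison (c) gives
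\begin{equation}\label{eq-etale-modp}
\rH^i_\et(X_{\Kbar},\Fp)\otimes_{\Fp}\cO[1/\xi]=\rH^i(\cD)[1/\xi].
\end{equation}

\subsection{The \'etale lattice}

\begin{proof}[Proof of Theorem \ref{thm-lattice}]
By assumption, the minimal complex of $C$ has $\rd^{i-1}=\rd^i=0$. We have $\Delta^\bullet\otimes^{\mathbb L}\Ac\simeq\Cbar$, and $\bA\to\Ac$ is an injective local map. So the minimal complex of $\Delta^\bullet$ has the same property. Hence $\mathfrak M=\rH^i(\Delta^\bullet)$ is free, its formation commutes with base change, and $\mathfrak M\otimes\Ac=M\otimes\Ac$. Let $\cK_r(M)$ be the kernel of $\Theta+r$ on this module. Then
\[
\cK_r(M)=\lambda^r\,\mathfrak M\otimes_\bA(\bA+p\Ac).
\]

Let $r\ge i$ and $T=\rH^i_\et(X_{\Kbar},\Z_p)$. By Proposition \ref{prop-etale}, $T(r)=\rH^i(\Z_p(r)_X)$. By \eqref{eq-twist} and Lemma \ref{lem-fil} (1), multiplication by $\lambda^r$ gives a map $T\to T_r(M)$. These maps are compatible with cup products.

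(1) Suppose that $x\in T(r)$ maps into $p\cK_r(M)$, and let $m$ be its image in $\mathfrak M/p$. Then $\varphi(m)=\xi^{pr}m$, and $m\in\xi^{2p}\mathfrak M/p$ by \eqref{eq-Kmodp}. If $m\ne0$, let $v(m)$ be the least valuation of its coordinates. We get $p\,v(m)\le pr+v(m)$, so $v(m)<2p$, a contradiction. Thus $m=0$, and $x\in pT(r)$ by \eqref{eq-etale-modp}.

So $T(r)\to\cK_r(M)$ is injective modulo $p$. It is therefore injective, with torsion free cokernel. By the rational crystalline comparison theorem \cite{Faltings,BMS1}, the space $\rF^r(B_\cris\otimes M)^{\varphi=p^r}$ has dimension equal to the rank of $T$. Hence $T_r(M)/T$ is torsion, and so it is zero.

(2) Let $E/W$ be a lift of an ordinary elliptic curve other than the canonical lift, and let $X=E^i$ and $r=i$. The group $\rH^1_\cris(E/W)$ is an extension of $We$ by $Wu$, where $\varphi(u)=u$ and $\varphi(e)=pe$. By Theorem \ref{thm-main} and the exactness of $T_\cris$, the lattice $\rH^1_\et(E_{\Kbar},\Z_p(1))$ is an extension of $\Z_pe$ by $\Z_p\bt u$.

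Take exterior powers, and let $u_X$ and $e_X$ be the products of the classes $u$ and $e$ of the $i$ factors. As in (1), both $T(i)$ and $T'=T_i(M)(i)$ lie in $V=T(i)[\frac1p]$. This space has the line $V_0=\mathbb Q_p\bt^iu_X$ and the quotient $V_1=\mathbb Q_pe_X$. The lattice $T(i)$ meets $V_0$ in $\Z_p\bt^iu_X$, and its image in $V_1$ is $\Z_pe_X$. The image of $T'$ in $V_1$ is also $\Z_pe_X$, because $\Ac^{\varphi=1}=\Z_p$. But $\bt^i\in p^2\Ac$, since $i\ge2p-2$. So $\bt^iu_X/p$ vanishes modulo $p$, and it belongs to $T'$.

The Serre--Tate parameter of $E$ is not a root of unity. Hence some element of $G_{K(\mu_{p^\infty})}$ acts on $\rH^1_\et(E_{\Kbar},\Z_p)$ by a nontrivial unipotent matrix. Let $\nu$ be its logarithm on $V$. Then $\nu^i$ factors through an isomorphism $V_1\to V_0$. So every $G_K$-automorphism of $V$ acts on $V_0$ and $V_1$ by the same scalar. If it carried $T'$ onto $T(i)$, that scalar would be a unit on $V_1$ and divisible by $p$ on $V_0$. This is impossible.
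\end{proof}

\subsection{Betti numbers modulo $p$}

\begin{proof}[Proof of Theorem \ref{thm-Betti}]
Let $\pi\colon\Cbar/p\to\Lambda\otimes_kC/p$ be reduction modulo the $\gamma_b(z)$ with $b\ge1$. By \eqref{eq-structure}, it restricts to an isomorphism $\cD/\xi^p\simeq\Lambda\otimes_kC/p$. We claim that it identifies the connecting map of
\[
0\to\cD/\xi^p\xrightarrow{\ \xi^p\ }\cD/\xi^{2p}\to\cD/\xi^p\to0
\]
with $\delta_0^{-1}\otimes Q$.

We use $\cK$ and $\cI$ from the proof of Proposition \ref{prop-key}, term by term. Let $x\in C^i$, and let $x'\in C^i$ lift $\Theta(x)$. The element of $\Delta_\Lambda$ that $\pi$ sends to $x$ is killed by $\Theta$. Hence its coefficient of $z$ in $\Lambda\langle z\rangle\otimes C^i/p$ is $\delta_0^{-1}x'$. So there is an $s(x)\in\cK$ with
\[
s(x)\equiv x+\delta_0^{-1}zx'\pmod{\cI}.
\]
Suppose that $x$ is a cocycle modulo $p$. Write $\rd x=py$ and $\rd x'=pw$, and let $y'$ lift $\Theta(y)$. Then $w-y'$ represents $Q(x)$. The element $\rd s(x)$ is divisible by $p$ in $\Cbar$, and $\cI$ is $p$-saturated. Therefore
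\[
\rd s(x)-p\,s(y)\equiv pz\,\delta_0^{-1}(w-y')\pmod{p\cI}.
\]
By \eqref{eq-Kmodp} we have $\cK/(p\cK+p\cI)=\cD/\xi^{2p}$. In this quotient the class of $pz\,h$, for $h\in\Cbar$, depends only on $\pi(h)$, and $pz=\xi^p$. This proves the claim, and with it $Q^2=0$.

A perfect complex over a valuation ring is a sum of elementary complexes. So $\cD$ is a sum of shifts of $\cO$ and of complexes $\cO\xrightarrow{a}\cO$ in degrees $j,j+1$, with $0<v(a)<\infty$. By \eqref{eq-etale-modp}, the number of copies of $\cO$ in degree $i$ is $\dim\rH^i_\et(X_{\Kbar},\Fp)$. The cohomology of $\cD/\xi^p$ is free over $\Lambda$, so $v(a)\ge p$. On the summand attached to $a$, the connecting map is $a/\xi^p$. The cokernel of $\delta_0^{-1}\otimes Q$ is free over $\Lambda$, so either $v(a)=p$ or $v(a)\ge2p$. Let $m_j$ be the number of summands in degrees $j,j+1$ with $v(a)\ge2p$. Then
\[
\dim_k\rH^i\bigl(\rH^*_\dR(X_k/k),Q\bigr)=\dim_{\Fp}\rH^i_\et(X_{\Kbar},\Fp)+m_{i-1}+m_i .
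\]
This proves the inequality.

It remains to show that $m_j=0$ for $j\le2p-3$. We follow an argument of Li and Liu \cite{LL23}. Let $a$ generate the annihilator of the torsion in $\rH^{j+1}(\cD)$. By \eqref{eq-cone}, the semilinear map $\psi_j\colon\rH^{j+1}(N^j\Delta^\bullet/p)\to\rH^{j+1}(\cD)$ is injective. So $a^{1/p}$ kills the torsion in its source. Multiplication by $\xi^j$ on $\cD$ factors through $N^j\Delta^\bullet/p$. Hence $v(a)\le j+v(a)/p$, that is, $v(a)\le pj/(p-1)$. For $j\le2p-3$ this is less than $2p$.
\end{proof}

\end{document}
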